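\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\B}{\mathbb B}
\newcommand{\LB}{\mathbb L}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}

\title{Selberg, Koebe and Weyl}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound from below the number of resonances of a fixed member of a degenerating family of Kleinian groups, by studying the Selberg zeta function at complex values of the parameter. The groups are Koebe groups: they act on $\HH^{n+1}$, $n\ge2$, and are generated by a cocompact lattice of $\HH^n$ together with finitely many Schottky generators. They are Zariski dense, and their limit sets are fractals of dimension $\delta>n-1$. We prove that almost every such group has at least $cT^n$ resonances of height at most $T$ in a fixed vertical strip, along a sequence $T\to\infty$.

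Since $\delta\to n-1$ as the family degenerates, it follows that in every dimension at least three there are Zariski dense groups which attain the exponent of the fractal Weyl upper bound $O(T^{1+\delta})$ up to an arbitrarily small error.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a convex co-compact group of isometries of $\HH^{n+1}$ with quotient of infinite volume, and let $\delta=\delta(\Gamma)$ be the Hausdorff dimension of its limit set. The \emph{resonances} of $\Gamma$ are the poles of the meromorphic continuation of the resolvent $(\Delta-s(n-s))^{-1}$ on $\Gamma\backslash\HH^{n+1}$. We count them with multiplicity and set
\[
N_\Gamma(\sigma,T)=\#\{s\text{ resonance}:\ \Re s>\sigma,\ 0<\Im s<T\}.
\]
Following the work of Sj\"ostrand \cite{Sj}, the bound
\begin{equation}\label{e:upper}
N_\Gamma(\sigma,T)=O_\sigma(T^{1+\delta})
\end{equation}
was proved by Zworski \cite{Z99} for surfaces, by Guillop\'e--Lin--Zworski \cite{GLZ} for Schottky groups, and by Datchev--Dyatlov \cite{DD} in general. See \cite{Cu,So} for recent refinements when $\sigma>\delta/2$. The \emph{fractal Weyl law} is the conjecture that the exponent $1+\delta$ is attained once $\sigma$ is sufficiently negative \cite[Conjecture 5]{Z17}.

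Much less is known about lower bounds. The wave trace gives $T^{1-\epsilon}$ resonances in a wide strip (Guillop\'e--Zworski \cite{GZ}; see also \cite{JT,Sc}), which is fewer than a single closed geodesic produces. Jakobson--Naud \cite{JN10} obtained polynomial lower bounds on the local density of resonances for subgroups of arithmetic Fuchsian groups with $\delta>3/4$, using multiplicities in the length spectrum. Sharp counts are available for smooth trapped sets \cite{Dy} and for an exactly solvable quantum map \cite{NZ}.

Li, Matheus, Pan and Tao \cite{LMPT} proposed to approach the conjecture through degenerating families $\Gamma_z$ of Schottky groups. They describe the Selberg zeta function as $z\to0$, at heights bounded by a power of $1/|z|$. Here we also work with degenerating families, but we keep $z$ fixed and let the height tend to infinity. Our groups have a Fuchsian free factor in addition to their Schottky generators. We show that the Weyl law of this factor is inherited, as a lower bound, by almost every member of the family.

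\subsection{Example: a Fuchsian three-manifold with one handle}

Let $\Lambda$ be a Fuchsian group acting on the unit disc and uniformizing a closed surface. Let $a,b$ be two points of the disc in different $\Lambda$-orbits. For small $z>0$, consider the Kleinian group
\[
\Gamma_z=\Big\langle\Lambda,\ x\mapsto b+\frac z{x-a}\Big\rangle<\mathrm{PSL}_2(\C).
\]
Its limit set is the closure of a union of infinitely many disjoint circles.

\begin{thm}\label{t:example}
For small $z>0$, the group $\Gamma_z$ is convex co-compact and Zariski dense, and $1<\delta(\Gamma_z)\le1+Cz$. For almost every small $z$, there is $\sigma\in\R$ such that
\[
\limsup_{T\to\infty}\frac{N_{\Gamma_z}(\sigma,T)}{T^2}>0 .
\]
\end{thm}

For comparison, \eqref{e:upper} gives $N_{\Gamma_z}(\sigma,T)=O(T^{2+Cz})$.

\subsection{Main results: Koebe families}

Let $n\ge2$. We view the unit ball $\B\subset\R^n\subset\partial\HH^{n+1}$ as a copy of $\HH^n$. Let $\Lambda$ be a torsion-free cocompact lattice of orientation-preserving M\"obius maps of $\B$, and let $\Sigma=\Lambda\backslash\B$. Put $\rho=(n-1)/2$ and write the eigenvalues of the Laplacian on $\Sigma$ as $\rho^2+r_j^2$. By Weyl's law,
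\[
W(T):=\#\{j:\ 0<r_j<T\}\sim c_n\operatorname{vol}(\Sigma)\,T^n .
\]
Fix $g\ge1$. For $e\in\{1,\dots,2g\}$, let $\bar e=e+g\pmod{2g}$. Let $\iota(x)=x/|x|^2$.

\begin{defi}
Let $B_1,\dots,B_{2g}\subset\B$ be closed round balls whose $\Lambda$-translates are pairwise disjoint. Let $\fa_e=\fa_{\bar e}^{-1}$ be orientation-preserving M\"obius maps sending the exterior of $B_{\bar e}$ onto the interior of $B_e$. We call $\langle\Lambda,\fa_1,\dots,\fa_g\rangle$ a \emph{Koebe group}.

Choose M\"obius maps $h_e$ with $h_e(\overline\B)=B_e$ and $\fa_e=h_e\circ\iota\circ h_{\bar e}^{-1}$. The associated \emph{Koebe family} is
\[
\Gamma_z=\langle\Lambda,\fa_1(z),\dots,\fa_g(z)\rangle,\qquad \fa_e(z)=h_e\circ(z\iota)\circ h_{\bar e}^{-1},\qquad 0<z\le1 .
\]
\end{defi}

If $\Lambda$ were trivial, these would be classical Schottky groups. The manifold $\Gamma_z\backslash\HH^{n+1}$ is obtained by attaching $g$ handles to $\Lambda\backslash\HH^{n+1}$, and the parameter $z$ lengthens each handle by $y=\log(1/z)$.

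Our main result needs no smallness assumption on $z$ and no arithmetic assumption on $\Lambda$.

\begin{thm}\label{t:main}
Let $(\Gamma_z)$ be a Koebe family. Each $\Gamma_z$ is convex co-compact and Zariski dense, and $n-1<\delta(\Gamma_z)\le n-1+Cz^{n-1}$. Moreover:
\begin{enumerate}
\item For almost every $z\in(0,1)$,
\[
\sup_{\sigma\in\R}\ \limsup_{T\to\infty}\frac{N_{\Gamma_z}(\sigma,T)}{W(T)}\ge1 .
\]
\item For almost every $z\in(0,1)$,
\[
\liminf_{T\to\infty}\frac{N_{\Gamma_z}(-(\log T)^2,T)}{T^n}>0 .
\]
\item For every $\sigma<(n-1)/2$ and every $z_1\in(0,1)$, the set of $z\in(0,z_1)$ such that
\[
\limsup_{T\to\infty}N_{\Gamma_z}(\sigma,T)/T^n>0
\]
has positive measure.
\end{enumerate}
\end{thm}

Cocompact lattices exist in every dimension. Applying (3) with $\sigma=(n-1-\epsilon)/2$ and $z_1$ small, we obtain:

\begin{cor}\label{c:sharp}
For every $n\ge2$ and $\epsilon\in(0,1)$, there is a Zariski dense convex co-compact group $\Gamma$ of isometries of $\HH^{n+1}$, with $\delta\notin\mathbb Z$, such that
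\[
\limsup_{T\to\infty}\frac{N_\Gamma(\delta/2-\epsilon,\,T)}{T^{1+\delta-\epsilon}}=\infty .
\]
\end{cor}

The statement can also be made without reference to a family.

\begin{cor}\label{c:haar}
Fix $\Lambda$ and $g$. The conclusions of Theorem \ref{t:main} (1) and (2) hold for Haar-almost every tuple $(\fa_1,\dots,\fa_g)$ defining a Koebe group.
\end{cor}

\begin{rem}
1. We do not prove the fractal Weyl law. For a fixed Koebe group, our exponent $n$ is strictly smaller than $1+\delta$. The argument also gives nothing for surfaces or for Schottky groups, which have no cocompact Fuchsian factor. What it shows is that \eqref{e:upper} cannot be improved by a fixed power of $T$ for Zariski dense groups. To our knowledge, it is the first lower bound in a strip which is superlinear by a power of $T$, for hyperbolic manifolds with fractal limit set and no arithmetic structure.

2. The strip in Corollary \ref{c:sharp} ends just to the left of $\Re s=\delta/2$. For surfaces, this is the line at which Jakobson--Naud \cite{JN12} conjecture that infinitely many resonances begin.

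3. The result is not perturbative. At fixed $z$ and large $T$, the handles are much wider than a wavelength, and $\Sigma$ is not isolated in the trapped set. We do not claim that individual resonances of $\Gamma_z$ are close to those of $\Lambda$. Proposition \ref{p:mean} gives a bound in measure that holds at every large height.
\end{rem}

The proof makes the length $y$ of the handles complex. For $\Im y<0$, every closed geodesic that crosses a handle is damped at high frequency, so the zeros of the zeta function cannot escape to the right. At one value $y_*$ the damping is so strong that the zeros are essentially those of $\Lambda$. The sum of the $k$ largest real parts of the zeros, suitably localized, is subharmonic in $y$. Its value at $y_*$ therefore controls its values on most of the real axis.

Passing from one complex parameter to almost all real ones by subharmonicity is Herman's method for Lyapunov exponents \cite{He}. Pluripotential theory was brought to resonance counting by Christiansen and Hislop \cite{CH}, and was used in \cite{BCHP} for the global counting function of generic metrics. Lemma \ref{l:sub} is a variant of Vesentini's theorem on the spectral radius \cite{Ve}. For surfaces and real $y$, the positivity in Lemma \ref{l:damp} is the monotonicity of lengths under Thurston's strip deformations \cite{DGK}.

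\subsection{Notations}

\begin{itemize}
\item Constants $C$ depend only on the Koebe family, unless a subscript says otherwise.
\item For $x,x'\in\C^n$, we write $x\cdot x'=\sum x_ix_i'$ (bilinear), $q(x)=x\cdot x$, and
\[
[x,x']=1-2x\cdot x'+q(x)q(x').
\]
The Hermitian norm is $|x|$.
\item $d(\cdot,\cdot)$ is the hyperbolic distance in $\B$, and $|u'|$ is the conformal factor of a M\"obius map $u$.
\item $(s)_k=s(s+1)\cdots(s+k-1)$, and $\|\cdot\|_1$ is the trace norm.
\item $Q=\{y\in\C:\ \Re y>0,\ \Im y<0\}$.
\end{itemize}

\section{Preliminaries of Koebe groups}

\subsection{Selberg zeta functions}

For a closed geodesic $\gamma$, let $\ell(\gamma)$ be its length and $P_\gamma$ the derivative of a representative at its attracting fixed point. For large $\Re s$,
\[
Z(\Gamma,s)=\exp\Big(-\sum_{\gamma\text{ primitive}}\ \sum_{m\ge1}\frac1m\,\frac{e^{-sm\ell(\gamma)}}{\det(1-P_\gamma^m)}\Big),
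\]
where the geodesics are oriented. The abscissa of convergence is $\delta(\Gamma)$. We use two known facts.

\begin{itemize}
\item For convex co-compact $\Gamma$ of infinite covolume, $Z(\Gamma,s)$ extends holomorphically to $\{\Im s>0\}$. Its zeros there are the resonances, with the same multiplicities \cite{PP,BO99,Gu}.
\item The zeta function $Z_\Sigma$ of the closed manifold $\Sigma$ is holomorphic in $\{\Im s>0\}$. Its zeros there are the points $\rho+ir_j$ with $r_j>0$ \cite{BO95}.
\end{itemize}

When $\Lambda$ acts on $\HH^{n+1}$, each $P_\gamma$ gains the eigenvalue $e^{-\ell(\gamma)}$. Hence $Z(\Lambda,s)=\prod_{k\ge0}Z_\Sigma(s+k)$. Its zeros in $\{\Im s>0\}$ are the points $\rho+ir_j-k$, $k\ge0$.

\subsection{Branches and cycles}

By the Klein--Maskit combination theorems \cite{Ma}, $\Gamma_z$ is convex co-compact and is the free product of $\Lambda$ with the free group on $\fa_1(z),\dots,\fa_g(z)$. For indices $e,e'$, put
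\[
\cU_{ee'}=\{h_{\bar e'}^{-1}\gamma h_e:\ \gamma\in\Lambda,\ \gamma\ne1\text{ if }\bar e'=e\}.
\]
The union $\cU$ of these sets is closed under inversion. For $u\in\cU$, let
\[
\psi_u=\iota\circ u,\qquad J_u=|\psi_u'| .
\]
The translates of the balls $B_e$ are disjoint and do not accumulate in $\B$. So there is $\theta<1$ such that $\psi_u(\overline\B)\subset\theta^2\B$ for all $u\in\cU$.

We use the identity $|ux-ux'|^2=|u'(x)||u'(x')||x-x'|^2$ and the formula for $d$ in the ball model. For $u=h_{\bar e'}^{-1}\gamma h_e$ and $x,x'\in\B$, they give
\begin{equation}\label{e:kernel}
\frac{J_u(x)}{[\psi_ux,x']}=\frac{|u'(x)|}{|ux-x'|^2}=\frac{J_{u^{-1}}(x')}{[x,\psi_{u^{-1}}x']}
=\frac{m_e(x)\,m_{\bar e'}(x')}{\sinh^2\frac12d(\gamma h_ex,\,h_{\bar e'}x')},
\end{equation}
where $m_e=|h_e'|/(1-|h_e|^2)$. Take $x=x'=0$. A ball of large radius $R$ in $\B$ contains $\asymp e^{(n-1)R}$ points of a $\Lambda$-orbit, so
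\begin{equation}\label{e:sum}
\sum_{u\in\cU_{ee'}}J_u(0)^\sigma\asymp\frac1{\sigma-n+1},\qquad n-1<\sigma\le n .
\end{equation}

A \emph{cycle of length $m$} is a sequence $(e_0,u_1,e_1,\dots,u_m,e_m)$ with $e_m=e_0$ and $u_i\in\cU_{e_{i-1}e_i}$. To it we attach the map
\[
\varphi_z=(z\psi_{u_m})\circ\dots\circ(z\psi_{u_1}).
\]
For $0<z\le1$, this map is conjugate by $h_{e_0}$ to the cyclically reduced word $\fa_{e_m}(z)\gamma_m\cdots\fa_{e_1}(z)\gamma_1$. By the conjugacy theorem for free products, cycles up to rotation correspond bijectively to the conjugacy classes of $\Gamma_z$ that do not meet $\Lambda$. The remaining classes correspond bijectively to those of $\Lambda$.

\subsection{The Lie ball}

The Lie ball is the bounded convex domain
\[
\LB=\Big\{x\in\C^n:\ |x|^2+\sqrt{|x|^4-|q(x)|^2}<1\Big\}.
\]
It has the following classical properties \cite{Hu}:
\begin{itemize}
\item $\LB\cap\R^n=\B$, and $\lambda\LB\subset\LB$ for $\lambda\in\C$ with $|\lambda|\le1$;
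\item every M\"obius map preserving $\B$ extends to an automorphism of $\LB$;
\item $[x,x']\ne0$ for $x,x'\in\LB$.
\end{itemize}
For $n=2$ it is the bidisc in the coordinates $x_1\pm ix_2$. The first and third properties show that, for $x,x'\in\LB$,
\begin{equation}\label{e:xi}
[\lambda x,x']=(1-\lambda\xi_1)(1-\lambda\xi_2)\quad(\lambda\in\C),\qquad\text{with }|\xi_1|,|\xi_2|<1 .
\end{equation}

A M\"obius map sending $\overline\B$ into $\B$ is a contracting homothety, pre- and post-composed with M\"obius maps of $\B$. So it extends to a holomorphic self-map of $\LB$. In particular $\psi_u(\LB)\subset\theta^2\LB$.

By \eqref{e:kernel}, $J_u(x)=J_u(0)/[x,\psi_{u^{-1}}(0)]$. Thus $\log J_u$ extends holomorphically to $\LB$, and
\begin{equation}\label{e:dist}
|\log J_u(x)-\log J_u(0)|\le C\qquad(x\in\LB,\ u\in\cU).
\end{equation}

Now let $z\in\C$ with $|z|<1/\theta$. The maps $z\psi_u$ send $\LB$ into $\theta\LB$. So they contract the Carath\'eodory metric by a uniform factor $\theta_1<1$ (Earle--Hamilton). Each cycle therefore has a unique periodic orbit
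\[
x_i=z\psi_{u_i}(x_{i-1}),\qquad x_m=x_0,
\]
which is holomorphic in $z$ and real for real $z$. The eigenvalues of $d\varphi_z(x_0)$ have modulus at most $\theta_1^m$. For $z=e^{-y}$, define the \emph{complex length} of the cycle by
\[
\ell(y)=my-\sum_{i=1}^m\log J_{u_i}(x_{i-1}).
\]
For real $y\ge0$, this is the length of the corresponding closed geodesic, and $\det d\varphi_z(x_0)=\pm e^{-n\ell(y)}$. The last identity persists for complex $y$ by analytic continuation. Hence, for $\Re y\ge0$,
\begin{equation}\label{e:mult}
|e^{-\ell(y)}|\le\theta_1^m,\qquad |e^{-\ell(y)}|\le\prod_{i=1}^mCJ_{u_i}(0).
\end{equation}

\begin{lem}\label{l:delta}
For $0<z\le1$, the group $\Gamma_z$ is Zariski dense and $n-1<\delta(\Gamma_z)\le n-1+Cz^{n-1}$.
\end{lem}

\begin{proof}
Let $n-1<\sigma\le n$. By \eqref{e:sum} and \eqref{e:dist}, the sum of $e^{-\sigma\ell}$ over cycles of length $m$ lies between
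\[
\Big(\frac{C^{-1}z^\sigma}{\sigma-n+1}\Big)^m\quad\text{and}\quad\Big(\frac{Cz^\sigma}{\sigma-n+1}\Big)^m .
\]
The closed geodesics of $\Lambda$ contribute a convergent sum. This gives both bounds on $\delta$.

By Borel density, the Lie algebra of the Zariski closure of $\Gamma_z$ contains $\mathfrak{so}(n,1)$, which is maximal in $\mathfrak{so}(n+1,1)$. It is strictly larger than $\mathfrak{so}(n,1)$, because $\fa_1(z)$ does not preserve the unit sphere.
\end{proof}

\section{The zeta function for handles of complex length}

\subsection{On a half plane: Euler product}

Let $\Re s>n-1$ and $|z|<1/\theta$. On $2g$-tuples $f=(f_e)$ of functions in the Bergman space of $\LB$, define
\begin{equation}\label{e:L}
(\cL_{s,z}f)_e(x)=\sum_{e'}\ \sum_{u\in\cU_{ee'}}J_u(x)^s\,f_{e'}(z\psi_u(x)).
\end{equation}
Each summand factors through the restriction to a fixed relatively compact subdomain. So it has trace norm at most $C_sJ_u(0)^{\Re s}$. By \eqref{e:sum}, $\cL_{s,z}$ is a holomorphic family of trace class operators. The holomorphic fixed point formula \cite{Ru} gives
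\begin{equation}\label{e:trace}
e^{-smy}\tr\cL_{s,e^{-y}}^m=\sum_{\text{cycles of length }m}\frac{e^{-s\ell(y)}}{\det(1-d\varphi_z(x_0))},\qquad z=e^{-y}.
\end{equation}
Set
\[
F(s,w,z)=\det(1-w\cL_{s,z}),\qquad D(s,y)=Z(\Lambda,s)\,F(s,e^{-sy},e^{-y}).
\]
By \eqref{e:trace} and the description of the conjugacy classes,
\begin{equation}\label{e:DZ}
D(s,y)=Z(\Gamma_{e^{-y}},s)\qquad\text{for real }y\ge0\text{ and large }\Re s .
\end{equation}

\begin{lem}\label{l:damp}
For every cycle, $\Re\ell'(y)>0$ when $\Re y\ge0$. Consequently, there is $\sigma_1>n$ such that $D(s,y)\ne0$ whenever
\[
\Re s\ge\sigma_1,\qquad \Im s\ge0,\qquad y\in\overline Q .
\]
\end{lem}

\begin{proof}
Let $X(x)=(1,x,q(x))\in\C\oplus\C^n\oplus\C$. Let $\beta$ be the nondegenerate symmetric bilinear form with $\beta(X(x),X(x'))=[x,x']$. By \eqref{e:kernel}, there are linear maps $M_u$ such that
\[
M_uX(x)=J_u(x)^{-1}X(\psi_ux),
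\]
and the $\beta$-transpose of $M_u$ is $M_{u^{-1}}$. We also have $X(zx)=\Delta_zX(x)$, where $\Delta_z=\operatorname{diag}(1,z,z^2)$ is $\beta$-symmetric.

The matrix $M=\Delta_zM_{u_m}\cdots\Delta_zM_{u_1}$ has the eigenvector $X(x_0)$, with eigenvalue
\[
\lambda=\prod_iJ_{u_i}(x_{i-1})^{-1}.
\]
Its transpose has the eigenvector $X(x_0')$, where $x_0'\in\LB$ is the fixed point of $\psi_{u_1^{-1}}\circ z\circ\dots\circ\psi_{u_m^{-1}}\circ z$. The two eigenvalues agree, since $[x_0,x_0']\ne0$. Rotating the cycle gives in the same way pairs $x_i,x_i'\in\LB$.

We differentiate $MX(x_0)=\lambda X(x_0)$ and pair with $X(x_0')$. Since $z\partial_z\Delta_z=\operatorname{diag}(0,1,2)\Delta_z$, each of the $m$ factors $\Delta_z$ contributes one term:
\[
z\partial_z\log\lambda=\sum_{i=1}^m\frac{-2x_i\cdot x_i'+2q(x_i)q(x_i')}{[x_i,x_i']}.
\]
As $\ell=my+\log\lambda$ and $\partial_y=-z\partial_z$, we obtain
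\[
\ell'(y)=\sum_{i=1}^m\frac{1-q(x_i)q(x_i')}{[x_i,x_i']}.
\]
With the notation of \eqref{e:xi}, each summand equals
\[
\frac{1-\xi_1\xi_2}{(1-\xi_1)(1-\xi_2)}=\frac12\Big(\frac{1+\xi_1}{1-\xi_1}+\frac{1+\xi_2}{1-\xi_2}\Big).
\]
This has positive real part, which proves the first assertion.

Since $\ell$ is real on the real axis, it follows that $\Im\ell(y)\le0$ on $\overline Q$. For $\Im s\ge0$ and $\Re s\ge n$, we then get from \eqref{e:mult}
\[
|e^{-s\ell(y)}|\le|e^{-\ell(y)}|^{\Re s}\le\theta_1^{m(\Re s-n)}\prod_i(CJ_{u_i}(0))^n .
\]
The determinants in \eqref{e:trace} have modulus at least $(1-\theta_1)^n$. So, by \eqref{e:sum}, the right side of \eqref{e:trace} is $O(2^{-m})$ once $\Re s\ge\sigma_1$ with $\sigma_1$ large. The series for $\log F(s,e^{-sy},e^{-y})$ then converges, and $F\ne0$. Finally, $Z(\Lambda,s)\ne0$ for $\Re s>n-1$.
\end{proof}

\subsection{Long handles: spectral theory of $\Sigma$}

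To continue $\cL_{s,z}$ in $s$, we use the generating function
\[
P_{ee'}(s;x,x')=\sum_{u\in\cU_{ee'}}J_u(x)^s\,[\psi_ux,x']^{-s},\qquad\Re s>n-1 .
\]
Call $s$ \emph{admissible} if $|\Re s-\rho|\le1/2$, $\Im s\ge2$, and $s$ is at distance at least $e^{-\Im s}$ from all the points $\rho+ir_j$.

\begin{lem}\label{l:P}
There is $R_1>0$ such that $P_{ee'}$ extends meromorphically to $s\in\C$, with values in the bounded holomorphic functions on $\{|x|,|x'|<R_1\}\subset\C^n\times\C^n$. Its non-real poles are simple, and the residues are finite sums of products $a(x)b(x')$. For admissible $s$, we have $\sup|P_{ee'}|\le e^{C\Im s}$.
\end{lem}

\begin{proof}
Write $t=\Im s$ and
\[
c_\gamma(x,x')=\cosh^2\tfrac12d(\gamma h_ex,h_{\bar e'}x').
\]
In the hyperboloid model, $\cosh d$ is a bilinear function of the two points, and $\gamma$ acts by a matrix of norm $O(c_\gamma(0,0))$. So $c_\gamma$ extends holomorphically to a fixed neighbourhood of $(0,0)$, with
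\[
c_\gamma(x,x')=c_\gamma(0,0)\big(1+O(|x|+|x'|)\big)
\]
uniformly in $\gamma$. For $R_1$ small we therefore have $|\arg c_\gamma|\le1$. We also have $|c_\gamma|\ge1+\kappa$, for some $\kappa>0$ and every $\gamma$ allowed in $\cU_{ee'}$. By \eqref{e:kernel} and the binomial series,
\begin{equation}\label{e:binom}
P_{ee'}=\big(m_e(x)m_{\bar e'}(x')\big)^s\sum_{k\ge0}\frac{(s)_k}{k!}\sum_{\gamma\text{ allowed}}c_\gamma^{-s-k}.
\end{equation}

For $\Re s+k\ge n$, the inner sum converges and is at most $Ce^{|t|}(1+\kappa)^{n-\Re s-k}$. Moreover,
\[
\sum_k\frac{|(s)_k|}{k!}(1+\kappa)^{-k}\le\Big(1-\frac1{1+\kappa}\Big)^{-|s|}.
\]
So these terms are holomorphic, and they are bounded by $e^{C|s|}$ together with the prefactor. Finitely many values of $k$ remain. For these we may sum over all $\gamma\in\Lambda$, since the one term that may be missing is entire and bounded by $e^{C|s|}$.

Let $\phi_j$ be a real orthonormal basis of eigenfunctions on $\Sigma$. For large $\Re s$, the pre-trace formula gives
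\begin{equation}\label{e:pretrace}
\sum_{\gamma\in\Lambda}c_\gamma(x,x')^{-s}=\sum_jH_s(r_j)\,\phi_j(h_ex)\,\phi_j(h_{\bar e'}x').
\end{equation}
Here $H_s$ is the Selberg transform of $\cosh^{-2s}(d/2)$. Computing in the upper half-space model,
\begin{align*}
H_s(r)&=\int_0^\infty\!\!\int_{\R^{n-1}}\Big(\frac{4v}{|\xi|^2+(1+v)^2}\Big)^sv^{\rho+ir}\,\frac{d\xi\,dv}{v^n}\\
&=(4\pi)^{n/2}\,\frac{\Gamma(s-\rho+ir)\,\Gamma(s-\rho-ir)}{\Gamma(s)\,\Gamma(s+1-n/2)} ,
\end{align*}
by two beta integrals and the duplication formula.

The function $\phi_j(v)\exp(\tau\sqrt{\rho^2+r_j^2})$ is harmonic on $\Sigma\times(-\frac12,\frac12)_\tau$, with $L^2$ norm $O(e^{|r_j|/2})$. We apply the interior estimates for elliptic equations with analytic coefficients and decrease $R_1$ once more. Then every $\phi_j\circ h_e$ extends holomorphically to $|x|<R_1$ and is $O(e^{|r_j|/2})$ there.

By Stirling's formula, $H_s(r)=O(r^{C_s}e^{-\pi r})$ as $r\to\infty$, locally uniformly in $s$. So \eqref{e:pretrace} converges and is meromorphic on $\C$. Its non-real poles are simple, lie among the points $\rho\pm ir_j-k$, and have residues of the stated form.

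Finally, let $s$ be admissible and $0\le k\le n$. Stirling's formula gives
\[
|H_{s+k}(r_j)|\le Ce^{t}\,(1+t+|r_j|)^C\,e^{-\pi(|r_j|-t)_+}.
\]
Together with Weyl's law, this bounds \eqref{e:pretrace} at $s+k$ by $e^{Ct}$.
\end{proof}

For small $R_2$ and $|z|<R_2/2$, formula \eqref{e:L} also defines an operator on the Bergman spaces of the ball $\{|x|<R_2\}\subset\LB$. This operator has the same traces \eqref{e:trace}, hence the same determinant $F$. We keep the notation $\cL_{s,z}$ for it.

\begin{lem}\label{l:L}
There are $R_2,z_0,C_0>0$ and a discrete set $\mathcal S\subset\C$ such that $\cL_{s,z}$ extends to a holomorphic family of trace class operators for $s\notin\mathcal S$ and $|z|<z_0$. At each non-real point of $\mathcal S$, it has at most a simple pole, with residue of finite rank bounded independently of $z$. For admissible $s$,
\[
\|\cL_{s,z}\|_1\le e^{C_0\Im s}.
\]
\end{lem}

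\begin{proof}
Let $\mathcal P_d$ be the space of homogeneous polynomials of degree $d$, with the norm of $L^2(S^{n-1})$ for the uniform probability measure. Expand
\[
[w,x']^{-s}=\sum_dE_d(w,x'),
\]
where $E_d$ is homogeneous of degree $d$ in each variable. On unit vectors, $E_d$ is the Gegenbauer polynomial $C_d^{(s)}(w\cdot x')$. Consider the operator
\[
A_d(s):\mathcal P_d\to\mathcal P_d,\qquad A_d(s)p=\int_{S^{n-1}}E_d(\cdot,x')p(x')\,dx' .
\]
The space $\mathcal P_d$ is the orthogonal sum of the subspaces $q^j\mathcal H_{d-2j}$, where $\mathcal H_l$ denotes the harmonic polynomials of degree $l$. By Gegenbauer's connection formula \cite[(18.18.16)]{DLMF}, $A_d(s)$ acts on $q^j\mathcal H_{d-2j}$ as the scalar
\[
\frac{(s)_{d-j}\,(s+1-n/2)_j}{(n/2)_{d-j}\;j!}.
\]
It follows that $\|A_d(s)^{-1}\|\le C_s2^d$ for $s$ outside a discrete subset of $\R$. The constant $C_s$ is locally bounded, and is uniformly bounded on admissible $s$.

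Let $P^{(d')}_{ee'}$ be the part of $P_{ee'}$ of degree $d'$ in $x'$. For $p\in\mathcal P_{d'}$ and $\Re s>n-1$,
\begin{equation}\label{e:cont}
\sum_{u\in\cU_{ee'}}J_u(x)^s\,p(z\psi_ux)=z^{d'}\int_{S^{n-1}}P_{ee'}^{(d')}(s;x,x')\,(A_{d'}(s)^{-1}p)(x')\,dx' .
\end{equation}
We use the right side to define the continuation.

The spaces $\mathcal P_d$ are mutually orthogonal in the Bergman space. On $\mathcal P_d$, the normalized Bergman norm equals $R_2^d$ times the norm of $L^2(S^{n-1})$, up to a factor $C_n^{d+1}$. By Cauchy's estimates, the block of \eqref{e:cont} from $\mathcal P_{d'}$ to $\mathcal P_d$ therefore has trace norm at most
\[
C_s\,\sup|P_{ee'}|\,\Big(\frac{C_nR_2}{R_1}\Big)^d\Big(\frac{C_n|z|}{R_1R_2}\Big)^{d'} .
\]
Choose $R_2$, and then $z_0$, so that both ratios are at most $1/2$. The blocks are then summable, and all the assertions follow from Lemma \ref{l:P}.
\end{proof}

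\subsection{Extension to all lengths}

We remove the restriction $|z|<z_0$ by a classical argument of Hartogs type.

\begin{prop}\label{p:D}
The function $D(s,y)$ extends holomorphically to $\{\Im s>0\}\times\{\Re y>\log\theta\}$. For real $y\ge0$, it equals $Z(\Gamma_{e^{-y}},s)$.
\end{prop}

\begin{proof}
Write $F(s,w,z)=\sum_ja_j(s,w)z^j$. By Lemma \ref{l:L}, the coefficients $a_j$ are holomorphic on $(\C\setminus\mathcal S)\times\C$, and the series converges locally uniformly for $|z|<z_0$.

Let $v$ be the upper semicontinuous regularization of $\limsup_j j^{-1}\log|a_j|$. It is plurisubharmonic (or identically $-\infty$) and is at most $\log(1/z_0)$. Being bounded above, it extends across $\mathcal S\times\C$, and it is constant by Liouville's theorem. For $\Re s>n-1$, the series converges on $|z|<1/\theta$, so $v\le\log\theta$ there, and hence everywhere. By Hartogs' lemma, $F$ is holomorphic on
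\[
(\C\setminus\mathcal S)\times\C\times\{|z|<1/\theta\}.
\]

Let $s_0\in\mathcal S$ be non-real, and let $N$ bound the rank of the residue at $s_0$. For $|z|<z_0$, write $\cL_{s,z}$ as its polar part plus a regular part $\cL^{\rm reg}_{s,z}$. Then
\[
|F|\le(1+\|w\cL_{s,z}\|)^N\exp\|w\cL^{\rm reg}_{s,z}\|_1 .
\]
So each $(s-s_0)^Na_j$ is holomorphic at $s_0$. By the maximum principle in $s$, the function $(s-s_0)^NF$ is holomorphic near $s_0$ for all $|z|<1/\theta$.

Thus $D$ is meromorphic in $s$. For real $y\ge0$, it agrees with $Z(\Gamma_{e^{-y}},s)$ by \eqref{e:DZ}, so it has no pole in $\{\Im s>0\}$. The coefficients of its principal part at $s_0$ are holomorphic in $y$ and vanish for real $y\ge0$. Hence they vanish identically.
\end{proof}

\section{Counting zeros}

\subsection{The zeros at one complex length}

Fix a point
\[
y_*=y_1-i(C_0+1)\in Q,\qquad\text{with } y_1>\log(1/z_0).
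\]

\begin{lem}\label{l:center}
Let $0<\epsilon<1/20$. For large $T$, the function $D(\cdot,y_*)$ has at least $k$ zeros in the rectangle
\[
|\Re s-\rho|\le\epsilon,\qquad 2\epsilon T\le\Im s\le(1-2\epsilon)T,
\]
where $k=k(T)$ satisfies $k/W(T)\to(1-2\epsilon)^n-(2\epsilon)^n$.
\end{lem}

\begin{proof}
By Weyl's law, we can move the two horizontal sides inwards by at most $1$ so that every point of the boundary is admissible. On this boundary,
\[
|e^{-sy_*}|\le e^{-(C_0+1)\Im s}.
\]
Lemma \ref{l:L} then gives $\|e^{-sy_*}\cL_{s,e^{-y_*}}\|_1\le e^{-\Im s}$. Hence $D(s,y_*)=Z(\Lambda,s)(1+o(1))$ on the boundary.

Both functions are holomorphic inside, so they have the same number of zeros by Rouch\'e's theorem. The zeros of $Z(\Lambda,\cdot)$ in this rectangle are the points $\rho+ir_j$, and Weyl's law counts them.
\end{proof}

\subsection{A subharmonic function of the zeros}

\begin{lem}\label{l:sub}
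Let $\mathcal R\subset\{\Im s>0\}$ be a closed rectangle, let $G$ be a polynomial, and let $k\ge1$. Suppose that, for every $y\in\overline Q$, we have $\Re G<0$ at each zero of $D(\cdot,y)$ on $\partial\mathcal R$. Define
\[
\Phi(y)=\max_{\mathcal Z}\sum_{s\in\mathcal Z}\Re G(s),
\]
where $\mathcal Z$ runs over the collections of at most $k$ zeros of $D(\cdot,y)$ in $\mathcal R$, counted with multiplicity. The empty collection is allowed. Then $\Phi$ is continuous on $\overline Q$ and subharmonic in $Q$.
\end{lem}

\begin{proof}
By Lemma \ref{l:damp}, no $D(\cdot,y)$ with $y\in\overline Q$ vanishes identically. Fix $y'\in\overline Q$, and surround the zeros of $D(\cdot,y')$ in $\mathcal R$ by small disjoint discs. For $y$ near $y'$, all zeros in $\mathcal R$ lie in these discs. On the discs centred on $\partial\mathcal R$ we have $\Re G<0$, so the zeros there do not affect the maximum.

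By the Weierstrass preparation theorem, the zeros in the other discs are the roots of a monic polynomial whose coefficients are holomorphic in $y$. Thus $\Phi$ is continuous. Outside a discrete set of $y$, the roots are locally holomorphic functions of $y$. There, $\Phi$ is locally a maximum of finitely many harmonic functions. A continuous function that is subharmonic off a discrete set is subharmonic.
\end{proof}

Let $\omega$ be the harmonic measure of $\partial Q$ seen from $y_*$. It has a positive density on $(0,\infty)$. For real $y>0$, write $N_y=N_{\Gamma_{e^{-y}}}$.

\begin{prop}\label{p:mean}
Let $0<\epsilon<1/20$ and let $k=k(T)$ be as in Lemma \ref{l:center}. For all large $T$ and all $\sigma\in[-T^{1/3},\rho-4\epsilon]$,
\[
\int_0^\infty\Big(1-\frac{N_y(\sigma,T)}{k}\Big)_+d\omega(y)\le\frac{\sigma_1-\rho+4\epsilon}{\sigma_1-\sigma}.
\]
\end{prop}

\begin{proof}
Let $p=O_\epsilon(\log T)$ be the least positive integer such that
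\[
(\sigma_1-\sigma)\Big(\frac{1-4\epsilon}{1-2\epsilon}\Big)^{2p}\le\epsilon .
\]
Put
\begin{gather*}
\mathcal R=\{\sigma\le\Re s\le\sigma_1,\ \ \epsilon T\le\Im s\le(1-\epsilon)T\},\\
G(s)=s-\sigma-\epsilon-(\sigma_1-\sigma)\Big(\frac{2s/(iT)-1}{1-2\epsilon}\Big)^{2p}.
\end{gather*}
On $\mathcal R$ we have $|\Re s|\le T^{1/3}$, and so
\begin{equation}\label{e:G}
\Re G(s)=\Re s-\sigma-\epsilon-(\sigma_1-\sigma)\Big(\frac{2\Im s/T-1}{1-2\epsilon}\Big)^{2p}+O_\epsilon(T^{-1/3}\log T).
\end{equation}
For large $T$, it follows that $\Re G<0$ on the left, top and bottom sides of $\mathcal R$. By Lemma \ref{l:damp}, there are no zeros on the right side. Hence Lemma \ref{l:sub} applies.

Formula \eqref{e:G} also shows that $\Re G\le\sigma_1-\sigma$ on $\mathcal R$. So
\[
0\le\Phi\le(\sigma_1-\sigma)k\qquad\text{on }\overline Q .
\]
For real $y>0$, the zeros are resonances by Proposition \ref{p:D}, and therefore
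\[
\Phi(y)\le(\sigma_1-\sigma)\min\{k,\,N_y(\sigma,T)\}.
\]
At the $k$ zeros given by Lemma \ref{l:center}, formula \eqref{e:G} and the choice of $p$ give $\Re G\ge\rho-\sigma-4\epsilon$.

Since $\Phi$ is bounded and subharmonic,
\[
k(\rho-\sigma-4\epsilon)\le\Phi(y_*)\le\int_{\partial Q}\Phi\,d\omega\le(\sigma_1-\sigma)\Big(k-\int_0^\infty\big(k-N_y(\sigma,T)\big)_+\,d\omega(y)\Big).
\]
Rearranging gives the proposition.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{t:main}]
The geometric assertions were proved in Section 2. For $\sigma<\rho$, let
\[
f_\sigma(y)=\limsup_{T\to\infty,\ T\in\mathbb N}\frac{N_y(\sigma,T)}{W(T)} .
\]
Apply Fatou's lemma to Proposition \ref{p:mean}, and then let $\epsilon\to0$. We obtain
\begin{equation}\label{e:fatou}
\int_0^\infty(1-f_\sigma)_+\,d\omega\le\frac{\sigma_1-\rho}{\sigma_1-\sigma}.
\end{equation}

(1) As $\sigma\to-\infty$, the function $f_\sigma$ increases and the right side of \eqref{e:fatou} tends to $0$. Thus $\sup_\sigma f_\sigma\ge1$ for $\omega$-almost every $y>0$, and hence for Lebesgue-almost every $y>0$.

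(2) Fix $\epsilon$, and take $T=2^j$ and $\sigma=-j^{3/2}$ in Proposition \ref{p:mean}. This gives
\[
\omega\{y>0:\ N_y(-j^{3/2},2^j)<k(2^j)/2\}=O(j^{-3/2}).
\]
By the Borel--Cantelli lemma, almost every $y$ satisfies $N_y(-j^{3/2},2^j)\ge k(2^j)/2$ for all large $j$. For $2^j\le T<2^{j+1}$ and $j$ large, we have $(\log T)^2\ge j^{3/2}$. Assertion (2) follows.

(3) For $\sigma<\rho$, the right side of \eqref{e:fatou} is strictly less than $1$, and it does not depend on $y_1=\Re y_*$. The imaginary part of $y_*$ is fixed, so
\[
\omega\big((\log(1/z_1),\infty)\big)\to1\qquad\text{as }y_1\to\infty .
\]
For large $y_1$, inequality \eqref{e:fatou} is therefore incompatible with $f_\sigma=0$ almost everywhere on $(\log(1/z_1),\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:example}]
Take $n=2$, $g=1$, and
\[
h_1(x)=b+\eta\bar x,\qquad h_2(x)=a+\eta x,
\]
with $\eta>0$ small. Then $\fa_1(z)(x)=b+\eta^2z/(x-a)$, so Theorem \ref{t:main} applies.
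\end{proof}

\begin{proof}[Proof of Corollary \ref{c:haar}]
The coefficients $a_j$ in Proposition \ref{p:D} depend continuously on the maps $h_e$. So the zeta function is a Borel function of the generators, and the exceptional set is Borel.

After slightly enlarging the balls, any given tuple is a member $(\fa_e(z'))_{e\le g}$ of a Koebe family, with $z'<1$. For $b_1,\dots,b_g$ near the identity, replacing $h_e$ by $b_eh_e$ for $e\le g$ gives another Koebe family. Its generators are $b_e\fa_e(z)$. The map
\[
(b_1,\dots,b_g,z)\mapsto(b_e\fa_e(z))_{e\le g}
\]
is a submersion onto a neighbourhood of the given tuple. By Theorem \ref{t:main} and Fubini's theorem, the preimage of the exceptional set is null. Hence the exceptional set is null in that neighbourhood.
\end{proof}

\end{document}
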